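\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\mathbf e}
\newcommand{\q}{\mathfrak q}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Formal rigidity of parabolic diffeomorphisms]{Formal rigidity of parabolic diffeomorphisms\\ in several variables and\\ cohomological equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one variable, every formal class of parabolic germs splits into an infinite-dimensional family of analytic classes, and formal solutions of cohomological equations usually diverge. We prove that both statements fail in several variables.

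For every $n\ge2$ there is a nonempty open set of germs of $(\C^n,0)$ tangent to the identity which are formally rigid: every holomorphic germ formally conjugate to one of them is analytically conjugate to it. For the same germs $F$, every formal solution of $H\circ F-H=g$, with $g$ holomorphic, converges.

The hypotheses are a condition on the quadratic part, made explicit for $n=2$, and the generic condition that two pairs of parabolic curves split.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Motivation}
Two germs $f(z)=z+z^2+\cdots$ of $(\C,0)$ are formally conjugate as soon as their cubic coefficients agree. Their analytic classification requires a pair of functions, the \emph{\'Ecalle--Voronin moduli}, and the moduli can be prescribed freely \cite{E2,Vo}. Hence no such germ is determined by its formal class.

Resman \cite{Re} asked whether the missing information is visible in the $\varepsilon$-neighborhoods of orbits. She found that one coefficient of their directed area solves a \emph{cohomological equation} $H\circ f-H=g$, and that the sectorial solutions glue to a global one only for special $f$. It was later shown in \cite{KMRR} that the moduli can be read from one orbit and, for real orbits, from the length of its $\varepsilon$-neighborhoods. The article \cite{Re} closes with the analytic classification problem in dimension two, which it treats for certain skew products. We take up that problem in the following form.

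\smallskip
\emph{For a germ of $(\C^n,0)$ tangent to the identity, how much of the analytic class is missing from the formal class?}
\smallskip

The known results suggest that much is missing. \'Ecalle \cite{E3} attached resurgent invariants to the characteristic directions of such germs; see also \cite{Ha} and the survey \cite{Ab}. The infinitesimal generator is a Gevrey series \cite{BL}, in general divergent. Special families in dimension two that have been classified, such as those of \cite{VG,KlS}, have functional moduli within a formal class. On the other hand, Rib\'on \cite{Ri} found formal classes in which every germ has a divergent generator, so the formal class can carry analytic information.

We show that, on an open set of germs in every dimension $n\ge2$, \emph{nothing} is missing. The Stokes phenomenon of these germs is not trivial, but it is determined by the formal class. Rigidity of this kind is known for nonsolvable groups of germs \cite{CM}. We know of no earlier example among single germs tangent to the identity, apart from the identity itself.

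\subsection{Definitions and main results}\label{defs}
Let
$$F(z)=z+P(z)+O(|z|^3)$$
be a holomorphic germ of $(\C^n,0)$, with $P$ homogeneous quadratic. We also regard $P$ as a vector field. Let $\hat X=P+\cdots$ be the formal vector field with $F=\exp\hat X$. We call $F$ \emph{formally rigid} if every holomorphic germ formally conjugate to $F$ is analytically conjugate to $F$.

A vector $v\ne0$ is \emph{characteristic} if $P(v)=v$. Its \emph{directors} are the eigenvalues of $DP(v)-I$ on $\C^n/\C v$. Suppose that they have negative real parts. Then $d\hat\gamma/dt=\hat X(\hat\gamma)$ has a formal solution $\hat\gamma=-v/t+\cdots$ in powers of $t^{-1}$ and $t^{-1}\log t$. It is unique once the coefficient of $t^{-2}$ is required to lie in a fixed complement of $\C v$. For any long truncation $\hat\gamma_M$, the limits
$$\gamma^\pm(t)=\lim_{j\to\infty}F^{\mp j}\big(\hat\gamma_M(t\pm j)\big),\qquad |\arg(\pm t)|<3\pi/4,\ |t|\gg1,$$
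exist, are asymptotic to $\hat\gamma$, and satisfy $\gamma^\pm(t+1)=F(\gamma^\pm(t))$. They parametrize the attracting and the repelling \emph{parabolic curve} of \'Ecalle and Hakim \cite{E3,Ha}.

Our hypothesis on $P$, called \emph{admissibility}, is given in Definition~\ref{adm}. An admissible $P$ has three distinguished characteristic vectors $v_0,v_1,v_2$. The directors of $v_0$ have positive real parts. Those of $v_1$ and $v_2$ are written $-\beta_j$ and $-\beta'_j$. They have negative real parts, and $\Re\beta_1$, $\Re\beta_1'$ are the largest among the $\Re\beta_j$, $\Re\beta_j'$ respectively.

\begin{definition}[Splitting vectors]
Let $\gamma_1^\pm$ and $\gamma_2^\pm$ be the parabolic curves at $v_1$ and $v_2$. The branches of $\log t$ are chosen to agree in the upper half-plane for $v_1$ and in the lower one for $v_2$. Put
\begin{align*}
\sigma_1(F)&=\lim_{T\to\infty}T^{1-\beta_1}e^{2\pi T}\big(\gamma_1^+(iT)-\gamma_1^-(iT)\big),\\
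\sigma_2(F)&=\lim_{T\to\infty}T^{1-\beta'_1}e^{2\pi T}\big(\gamma_2^+(-iT)-\gamma_2^-(-iT)\big).
\end{align*}
The limits exist by Proposition~\ref{split}.
\end{definition}

\begin{theorem}[Formal rigidity]\label{rig}
Let $P$ be admissible, $\sigma_1(F)\ne0$ and $\sigma_2(F)\ne0$. Let $G$ be a holomorphic germ and $\hat\Phi$ a formal diffeomorphism with $\hat\Phi\circ F=G\circ\hat\Phi$. Then $\hat\Phi\circ\exp(\tau\hat X)$ converges for some $\tau\in\C$. In particular, $F$ is formally rigid.
\end{theorem}

\begin{theorem}[Convergence of solutions of cohomological equations]\label{coh}
Let $F$ be as in Theorem~\ref{rig} and $g\in\C\{z\}$. Every solution $\hat H\in\C[[z]]$ of $\hat H\circ F-\hat H=g$ converges.
\end{theorem}

Fix a ball centered at the origin. Let $\mathcal G$ be the affine Banach space of bounded holomorphic maps $\id+O(|z|^2)$ on it.

\begin{theorem}[Abundance of rigid germs]\label{abund}\
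\begin{enumerate}
\item For every $n\ge2$, the set of admissible $P$ has nonempty interior.
\item The map $P(x,y)=(x^2+axy,\,y^2+bxy)$ is admissible if
$$|a-\tfrac12|<\tfrac12,\qquad|b-\tfrac12|<\tfrac12,\qquad \tfrac1{1-a}+\tfrac1{1-b}\notin\Z,$$
and $k(1-b)-k'(1-a)\notin\{0,1,-1\}$ for all integers $k,k'\ge0$, not both zero.
\item Let $P$ be admissible. Among the maps in $\mathcal G$ with quadratic part $P$, those with $\sigma_1=0$ or $\sigma_2=0$ form a proper analytic subset. The $\sigma_j$ are also continuous as $P$ varies in the open set constructed for $(1)$.
\end{enumerate}
\end{theorem}

The last two conditions in (2) hold on an open dense subset of full measure of the product of the two discs. Since $a$ and $b$ may be arbitrarily small, a weak generic coupling of two one-dimensional parabolic germs is already rigid.

\begin{corollary}\label{cor}
For every $n\ge2$ there is a nonempty open subset of $\mathcal G$ on which the formal and the analytic classification coincide. Every germ formally conjugate to one of its elements has a divergent infinitesimal generator.
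\end{corollary}

The mechanism is the following. Orbits that leave the origin along $v_0$, pass between $v_1$ and $v_2$, and return along $v_0$ define a transition map. In Section~\ref{fact} we factor it in two ways into parts with positive, zero and negative Fourier modes. Both middle factors turn out to be formal invariants. Their difference is exponentially small, and it pairs the Stokes data at $v_1$ with those at $v_2$. By Section~\ref{modes}, the two sets of data depend on different powers of the distance to the origin. In Section~\ref{proofs} we deduce that the pairing determines both. Sections~\ref{geom} and~\ref{sect} are preparatory, and Theorem~\ref{abund} is proved in Section~\ref{ex}.

Several ingredients come from earlier work. The solutions of $P$ are viewed as charts of an affine structure, as in \cite{AT}. Splitting constants of parabolic curves are familiar from the theory of separatrix splitting \cite{GS}. The passage from one factorization to the other is modeled on wall-crossing formulas \cite{KS}.

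\section{Admissible quadratic parts}\label{geom}

\subsection{Coordinates at $v_1$ and $v_2$}\label{local}
Let $v$ be a characteristic vector whose directors $-\beta_1,\dots,-\beta_{n-1}$ are distinct and satisfy
\begin{equation}\label{bunch}
\Re\beta_1>0,\qquad \Re\beta_1>\Re\beta_j>\tfrac12\Re\beta_1\quad(j\ge2).
\end{equation}
We write $\beta$ both for this vector and for the diagonal matrix. Put $z=x(v+u)$, with $u$ in a complement of $\C v$, and $r=\log(-1/x)$. In a suitable basis, the equation $dz/d\zeta=P(z)$ becomes
$$du/dr=\beta u+O(|u|^2),\qquad d\zeta/dr=e^r\varpi(u),\quad\varpi(0)=1 .$$
By \eqref{bunch} there are no resonances. By Poincar\'e's theorem we may change $u$ so that $du/dr=\beta u$. Put
$$s_0=\int_0^\infty e^{r-\varsigma}\varpi(e^{-\beta\varsigma}u)\,d\varsigma=e^r(1+O(|u|)),\qquad y_0=e^{-\beta r}u .$$
These are local coordinates in which $P=\partial/\partial s_0$, and
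\begin{equation}\label{homog}
s_0(z/T)=Ts_0(z),\qquad y_0(z/T)=T^{-\beta}y_0(z).
\end{equation}
The point $iv$ has coordinates $(i,0)$. A solution with a given value of $y_0$ exists for all small $s_0$ of bounded argument, and $s_0z\to-v$ on it as $s_0\to0$.

\subsection{Connections}\label{conn}
For $\eta>0$, consider the sectors, spread over the plane,
$$S_1=\{-\tfrac{3\pi}2-\eta<\arg\zeta<\tfrac\pi2\},\qquad S_2=\{-\tfrac\pi2<\arg(\zeta-i)<\tfrac{3\pi}2+\eta\}.$$
Glue them along the half-plane $\Re\zeta>0$ only. Join the result to its mirror image in the imaginary axis, along the open segment $(0,i)$. This gives a simply connected Riemann surface $\D$ with two \emph{vertices} $0$ and $i$, which do not belong to it.

A \emph{connection} for $P$ consists of characteristic vectors $v_0,v_1,v_2$ and a holomorphic solution $Z$ of $Z'=P(Z)$ on some $\D$, with the following properties. The directors of $v_0$ have positive real parts. The directors $-\beta_j$ of $v_1$ and $-\beta'_j$ of $v_2$ are as in Subsection~\ref{local}. Finally, uniformly,
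\begin{gather*}
\zeta Z\to-v_1\ \text{ at the vertex }0,\qquad(\zeta-i)Z\to-v_2\ \text{ at the vertex }i,\\
\zeta Z\to-v_0\ \text{ as }\zeta\to\infty .
\end{gather*}

Connections persist under small changes of $P$ and of the initial value, up to a similarity in $\zeta$ and a decrease of $\eta$. On compact sets this is continuous dependence, and near the vertices it follows from Subsection~\ref{local}. Near infinity, $W=\zeta Z$ satisfies, along rays,
\begin{equation}\label{sink}
dW/d\log|\zeta|=W+P(W).
\end{equation}
The point $-v_0$ is a sink of this equation, since its eigenvalues are $-1$ and the negatives of the directors.

Let $\xi$, in a small ball $\Xi\subset\C^{n-1}$, parametrize a transversal to $P$ at $Z(i/2)$. We obtain a family of solutions $Z(\zeta,\xi)$ with vertices $\zeta_1(\xi)\approx0$ and $\zeta_2(\xi)\approx i$. It is a local biholomorphism in $(\zeta,\xi)$, and
\begin{equation}\label{size}
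|Z(\zeta,\xi)|\le C/\operatorname{dist}(\zeta,\text{vertices}).
\end{equation}
Near the first vertex, $s_0=\zeta-\zeta_1(\xi)$ and $y_0=\omega(\xi)$, where $\omega$ is a local biholomorphism. Let $U_j=\partial/\partial\omega_j$ in the coordinates $(\zeta-\zeta_1,\omega)$, and $U=U_1$. Define $U'$ in the same way at the second vertex. Put
$$\ell_1=d(\zeta-\zeta_1),\qquad\ell_2=d(\zeta-\zeta_2).$$
Thus $\ell_1(U)=\ell_2(U')=0$. For $m\ge1$ put
$$\mathcal N_m=\big\{\nu-\langle l,\beta\rangle-m(1+\beta_1):\ \nu\in\{0,1+\beta_1,\dots,1+\beta_{n-1}\},\ l\in\N_0^{n-1}\big\},$$
and define $\mathcal N_m'$ likewise from $\beta'$. All these numbers have negative real part, except for the element $0$ of $\mathcal N_1$ and $\mathcal N_1'$.

\begin{definition}[Admissibility]\label{adm}
$P$ is \emph{admissible} if it has a connection such that
\begin{itemize}
\item[(A)] $\ell_2(U)\ne0$ and $\ell_1(U')\ne0$ at $\xi=0$, hence on $\Xi$ after shrinking;
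\item[(B)] $\mathcal N_m\cap\mathcal N'_m\subset\{0\}$ for every $m\ge1$.
\end{itemize}
\end{definition}

\section{Sectorial solutions}\label{sect}

In Sections~\ref{sect}--\ref{proofs}, $P$ is admissible and $\hat\Phi\circ F=G\circ\hat\Phi$. We write $f_M$ for the Taylor polynomial of degree $M$ of a series $\hat f$. We fix a large integer $N$, depending only on $P$ and its connection. After conjugating $G$ by $\Phi_N$, we may assume that
\begin{equation}\label{norm}
\hat\Phi=\id+O(|z|^{N+1}).
\end{equation}
A tilde marks objects attached to $G$, and juxtaposition of maps means composition. Estimates are uniform on compact subsets of $\Xi$. We shrink domains slightly, and apply Cauchy's inequalities, without comment.

\subsection{Fatou coordinates}
Let $Z(\zeta,\xi)$ be the family of Subsection~\ref{conn}, with $\epsilon$-neighborhoods of the vertices removed; $\epsilon>0$ is arbitrary. We shall also use the \emph{central family} of solutions near $-v_0/\zeta$, on $\{|\zeta|>\frac12,\ |\arg\zeta|<2\pi\}$.

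For large $\lambda\in\C$, the vector field $\lambda^2X_N(z/\lambda)$ is a small perturbation of $P$. Let $Z_\lambda(\zeta,\xi)$ be its solutions with the same initial values as $Z$, at a fixed base point. They converge to $Z$ on compact sets as $\lambda\to\infty$. Since $-v_0$ is a sink of \eqref{sink}, they extend to infinity, and $\zeta Z_\lambda\to-v_0$ there. Put
$$p=(t,\lambda\xi),\qquad\psi_\lambda(p)=\lambda^{-1}Z_\lambda(t/\lambda,\xi),\qquad\e=(1,0).$$
We use $\psi_\lambda$ as a chart. It is holomorphic in $\lambda$, and $X_N=\e$ in this chart.

We have $|\psi_\lambda|\asymp(|\lambda|+|t|)^{-1}$. By Gronwall's inequality, $D\psi_\lambda$ and its inverse are $O((|\lambda|+|t|)^K)$, where $K$ depends only on $P$. Also $F-\exp X_N=O(|z|^{N+1})$. Hence, for $N$ large, $F$ reads in the chart as
\begin{equation}\label{R}
F(p)=p+\e+R(p),\qquad|R|+|DR|=O\big((|\lambda|+|t|)^{-5}\big).
\end{equation}
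The same holds for $G$. Wherever the horizontal ray from $p$ to the right, respectively to the left, lies in the chart, the limits
$$\Psi^\pm(p)=\lim_{j\to\infty}\big(F^{\pm j}(p)\mp j\e\big)=p+O(|\lambda|^{-4})$$
exist. They satisfy $\Psi^\pm F=\Psi^\pm+\e$, and $\Psi^\pm-\id\to0$ as $|\Im t|\to\infty$. Where both are defined, the \emph{transition map}
$$h=\Psi^+(\Psi^-)^{-1}$$
commutes with the translation by $\e$.

\subsection{The generator and the conjugacy}
Let $\F$ be one of the operators $f\mapsto F^*f$ on vector fields and $f\mapsto G^{-1}fF$ on maps. Let $\hat f$ be its formal fixed point $\hat X$ or $\hat\Phi$.

We say that $z$ has \emph{forward scale} $T$ if $|F^jz|\le C_1/(T+j)$ for all $j\ge0$. \emph{Backward scale} is defined with $F^{-j}$. By \eqref{size} and \eqref{R}, we can choose $C_1$, depending only on $P$ and its connection, so that the following points have scale $T$ for large $T$.
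\begin{itemize}
\item The points of the petals $\Pi^\pm=\{x(v_0+u):|x|,|u|<\delta,\ |\arg(\mp x)|<3\pi/4\}$, with $T=1/|x|$. The scale is forward on $\Pi^+$ and backward on $\Pi^-$.
\item The points $\gamma_1^\pm(iT)$ and $\gamma_2^\pm(-iT)$, forward for $+$ and backward for $-$.
\item In both directions, the points $\psi_\lambda(t,\lambda\xi)$ with $|t-\lambda\zeta_1-iT|\le T/2$ or $|t-\lambda\zeta_2+iT|\le T/2$. Here $\lambda$ is real and $T=\rho|\lambda|$ with $0<\rho\le\frac12$. For $\lambda<0$ the points are taken in $S_1$ and $S_2$ respectively.
\end{itemize}
In the last case, how large $T$ must be depends on $\rho$, but $C_1$ does not.

\begin{proposition}[Sectorial solutions and their approximations]\label{approx}\
\begin{enumerate}
\item At points of large forward, respectively backward, scale $T$, the limit $f^\pm=\lim_j\F^{\pm j}f_M$ exists. It does not depend on $M\ge N$, and $f^\pm-f_M=O(T^{-M})$. In the charts,
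$$X^\pm=(\Psi^\pm)^*\e,\qquad\Phi^\pm=(\tilde\Psi^\pm)^{-1}\Psi^\pm .$$
\item The homogeneous part of $\hat f$ of degree $j$ is at most $C^jj!\,|z|^j$. There are $\kappa_0,\kappa>0$ such that $f^\pm-f_{\lfloor\kappa_0T\rfloor}=O(e^{-\kappa T})$ at points of scale $T$.
\item For each $L>0$ there are a ball $\B$ about $iv_1$ and holomorphic $f_T^\pm=f_N+O(T^{-N})$ on $T^{-1}\B$, such that
$$f^\pm_T-f^\pm=O(e^{-LT})$$
at all points of $T^{-1}\B$ of forward, respectively backward, scale $T$. The same holds at $-iv_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The value $(\F^jf)(z)$ is a function of $f(F^jz)$. Its Lipschitz constant is at most $\prod_{k<j}(1+C|F^kz|)=O((1+j/T)^K)$, with $K$ depending only on $P$ and $C_1$. We take $N>K+1$. Since $\F f_M-f_M=O(|z|^{M+1})$, the telescoping series converges and its sum is $O(T^{-M})$. For $\hat\Phi$, the same bound shows inductively that the $G$-orbits involved stay close to the $F$-orbit of $z$. The Lipschitz bound also gives independence of $M$. Taking $M=N$ gives the two formulas.

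(2) Use the central family with $\lambda>0$. On $\pm\Im t\ge\lambda$, the maps $h-\id$ and $\tilde h-\id$ are periodic and bounded, and they tend to zero at infinity. So they are $O(e^{-2\pi\lambda})$ on $\pm\Im t\ge2\lambda$. By (1), $f^+-f^-$ is exponentially small in $1/|x|$ on $\Pi^+\cap\Pi^-$ near the imaginary $x$-axis, uniformly in $u$.

The Ramis--Sibuya theorem \cite{Ba} states that bounded holomorphic functions on sectors covering a punctured disc, with differences $O(e^{-c/|x|})$, have a common asymptotic series with coefficients $O(C^jj!)$. The constants depend only on the bounds. So the part of degree $j$ of $\hat f$ is $O(C^jj!)$ at $v_0+u$, for $|u|<\delta$. A polynomial of degree $j$ is bounded on any fixed ball by $C^j$ times its maximum on a given smaller ball. This proves the first claim.

Let $M=\lfloor\kappa_0T\rfloor$ with $\kappa_0$ small. Then $f_M-f_N=O(T^{-N-1})$ on $|z|\le10C_1/T$. So $\F f_M-f_M$ is bounded on $|z|\le3C_1/T$, and it vanishes to order $M$. By the Schwarz lemma it is $O(3^{-M}(1+j/T)^{-M})$ at $F^jz$. The telescoping series is therefore $O(T3^{-M})$.

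(3) Put $J=\lfloor\Lambda T\rfloor$ and $f_T^\pm=\F^{\pm J}f_{\lfloor\kappa_0J\rfloor}$, with $\Lambda$ large. If $\B$ is small in terms of $\Lambda$, the first $J$ iterates of $T^{-1}\B$ in either direction stay close to the points $-v_1/(iT\pm j)$. So $f_T^\pm$ is defined and equals $f_N+O(T^{-N})$. If $z$ has scale $T$, then $F^{\pm J}z$ has scale $J$. By (2), $f_T^\pm(z)-f^\pm(z)=O(e^{-\kappa\Lambda T})$.
\end{proof}

\section{Two factorizations of the transition map}\label{fact}

For $\lambda>0$, the map $h$ is defined on the \emph{middle strip}, where both of the following inequalities hold:
\begin{equation}\label{halves}
\Im(t-\lambda\zeta_1)\ge\epsilon|\lambda|,\qquad\Im(t-\lambda\zeta_2)\le-\epsilon|\lambda| .
\end{equation}
Consider maps commuting with the translation by $\e$. We call such a map \emph{positive} if it differs from $\id$ by a series in positive powers of $e^{2\pi it}$, and is $\id+O(|\lambda|^{-4})$ on the first region in \eqref{halves}. This is required for every $\epsilon>0$ and $|\lambda|\ge\lambda(\epsilon)$. \emph{Negative} maps are defined with negative powers and the second region. A map is \emph{neutral} if it differs from $\id$ by a function of $(\lambda,\xi)$ which is $O(|\lambda|^{-4})$.

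The coefficient of $e^{2\pi imt}$ in a positive map, multiplied by $e^{2\pi im\lambda\zeta_1}$, is thus $O(e^{o(|\lambda|)})$.

\begin{proposition}[Factorizations]\label{factor}
On the middle strip,
$$h=A_+A_0A_-=B_-B_0B_+,$$
where $A_+,B_+$ are positive, $A_0,B_0$ are neutral, and $A_-,B_-$ are negative. The maps $A_+,A_0,A_-$ extend holomorphically in $\lambda$, with the same properties, to $-\pi/4\le\arg\lambda\le\pi$. The maps $B_+,B_0,B_-$ extend to $-\pi\le\arg\lambda\le\pi/4$.
\end{proposition}

\begin{proof}
Let $\vartheta=\arg\lambda\in[-\pi/4,\pi]$. The line
$$\Delta=\lambda\big(\tfrac i2+\R e^{i(\pi/4-\vartheta/2)}\big)$$
lies in the chart and has direction $\pi/4+\vartheta/2\in(0,\pi)$. We orient it upwards. It has $\lambda\zeta_1$ on its right and $\lambda\zeta_2$ on its left. We look for $\Gamma=\id+\varphi$ with $F\Gamma(p)=\Gamma(p+\e)$, that is,
\begin{equation}\label{diffeq}
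\varphi(p+\e)-\varphi(p)=R(p+\varphi(p)).
\end{equation}

Let $g$ be holomorphic on $\Delta+[0,1]$ and bounded by $(|\lambda|+|t|)^{-5}$. For $t\in\Delta+[\frac12,\frac32]$ put
$$Ig(t)=\int\frac{g(t')\,dt'}{1-e^{2\pi i(t-t')}},$$
integrating upwards along the parallel to $\Delta$ through $t-\frac12$. By the residue theorem, $Ig$ extends to $\Delta+[0,2]$ with $Ig(t+1)-Ig(t)=g(t)$. It is $O(|\lambda|^{-4})$, tends to $0$ at the lower end, and has a limit at the upper end. By Liouville's theorem, it is the only bounded solution tending to $0$ at the lower end. By \eqref{R}, $\varphi\mapsto I(R(\id+\varphi))$ is a contraction of the unit ball of bounded holomorphic maps. Its fixed point solves \eqref{diffeq} and is $O(|\lambda|^{-4})$.

Equation \eqref{diffeq} extends $\varphi$ to any nearby line, with the same bound and the same limits. Indeed, at distance $d$ from $i\lambda/2$ this takes $O(|\lambda|+d)$ steps, each of size $O((|\lambda|+d)^{-5})$. By uniqueness, $\varphi$ does not change when $\Delta$ is moved slightly. So we may keep $\Delta$ fixed while $\lambda$ varies locally, and $\varphi$ is holomorphic in $\lambda$.

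Consider the points of $\Delta$ that satisfy the first inequality in \eqref{halves}. The horizontal rays going from them to the right lie in the chart. Indeed, they stay to the right of $\Delta$, and on them $\arg(\zeta-\zeta_1)$ lies between $-\vartheta$ and $\pi-\vartheta$. Hence $\Psi^+\Gamma-\id$ is defined there. It is periodic, so it extends to the whole first region in \eqref{halves}, where it is $O(|\lambda|^{-4})$. Thus $\Psi^+\Gamma=A_+A_0$, where $A_0-\id$ is the limit of $\varphi$ at the upper end and $A_+$ is positive. In the same way $\Psi^-\Gamma$ is negative, and we call its inverse $A_-$. For $\lambda>0$ we get $h=A_+A_0A_-$.

For the second factorization, use the line $\lambda(\frac i2+\R e^{-i(\pi/4+\vartheta/2)})$. It has $\lambda\zeta_1$ on its left and $\lambda\zeta_2$ on its right. Normalize $\varphi$ to vanish at the upper end. Then $\Psi^+\Gamma=B_-B_0$ and $\Psi^-\Gamma=B_+^{-1}$.
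\end{proof}

\begin{lemma}\label{watson}
Let $E(\lambda)=O(e^{o(|\lambda|)})$ be holomorphic near infinity in a sector of opening greater than $\pi$. If $E$ is exponentially small along an interior ray, then $E=0$.
\end{lemma}

\begin{proof}
The Phragm\'en--Lindel\"of indicator of $E$ is nonpositive and trigonometrically convex \cite{Le}. It is negative in one interior direction, hence in all of them. So $E$ is exponentially small on a closed sector of opening greater than $\pi$. By Watson's lemma \cite{Ba}, such a function vanishes.
\end{proof}

\begin{proposition}[The neutral factors are formal invariants]\label{neutral}
We have $\tilde A_0=A_0$ and $\tilde B_0=B_0$.
\end{proposition}

\begin{proof}
Let $\lambda>0$ and let $t$ be near $i\lambda/2$. By Proposition~\ref{approx}(2), $\Phi^+-\Phi^-$ is exponentially small in $\lambda$, hence so is $\tilde h-h$. All positive and negative factors are exponentially close to $\id$ there. So $\tilde A_0-A_0$ and $\tilde B_0-B_0$ are exponentially small for $\lambda>0$. Apply Lemma~\ref{watson} for each $\xi$.
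\end{proof}

\section{Asymptotic properties of Fourier modes}\label{modes}

In this section $\lambda>0$. We work at $v_1$. The counterparts at $v_2$, with $-iv_2$ and $e^{-2\pi it}$ in place of $iv_1$ and $e^{2\pi it}$, follow by reversing time.

\subsection{Expansion of a mode}
By Proposition~\ref{approx}(2), an incomplete Laplace transform in $x$ (the Borel--Ritt--Gevrey theorem \cite{Ba}) gives a holomorphic vector field $Y$ on an open cone about $iv_1$, with $|Y-X_M|\le C^MM!\,|z|^{M+1}$ for all $M\ge 2$. After decreasing $\kappa_0$ and $\kappa$,
\begin{equation}\label{XY}
X^\pm-Y=O(e^{-\kappa T})
\end{equation}
at points of this cone of forward, respectively backward, scale $T$.

\begin{lemma}\label{flowbox}
On a smaller cone there are coordinates $(s,y)$ in which $Y=\partial_s$, such that, uniformly near $iv_1$,
$$\big(s(z/T)/T,\ T^\beta y(z/T)\big)\longrightarrow(s_0(z),y_0(z)),\qquad T\to\infty .$$
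\end{lemma}

Let $\delta,\rho_0>0$ be small. We call $p=\lambda(\zeta,\xi)$ a \emph{near point of scale $T$} if
$$\rho=T/\lambda<\rho_0,\qquad|\zeta-\zeta_1(\xi)-i\rho|<\delta\rho .$$
Estimates at near points are understood as $T\to\infty$, with $\rho$ in any compact subset of $(0,\rho_0)$. The points $T\psi_\lambda(p)$ then fill any compact subset of the open set
$$\Omega=\{|s_0-i|<\delta,\ y_0=\rho^\beta\omega(\xi):\ 0<\rho<\rho_0,\ \xi\in\Xi\}.$$
For $\Xi$ and $\rho_0$ small, negative maps are $\id+O(e^{-\pi\lambda})$ at near points. This error is $O(e^{-LT})$ as soon as $\rho_0<\pi/L$.

\begin{lemma}[Propagation of smallness]\label{small}
Let $\B\supset\Omega$ be a ball about $iv_1$, and let $C,c>0$. There are a compact set $\mathcal K\subset\Omega$ and a ball $\B'$ about $iv_1$ with the following property. For any $T>0$, a holomorphic map bounded by $e^{CT}$ on $\B$ and by $e^{-cT}$ on $\mathcal K$ is bounded by $e^{-cT/2}$ on $\B'$.
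\end{lemma}

Both lemmas are proved in the Appendix.

Since $X_N-Y=O(|z|^{N+1})$, the function $t-s\circ\psi_\lambda$ is independent of $t$ up to $o(1)$ at near points. Let $\theta_1(\lambda,\xi)$ be its value at $\zeta=\zeta_1(\xi)+i\rho$, for one fixed small $\rho$. Define $\theta_2$ likewise at $v_2$. By Lemma~\ref{flowbox}, $\theta_j/\lambda\to\zeta_j(\xi)$. Put
$$Q_1=\lambda^{1+\beta_1}e^{2\pi i(t-\theta_1)},\qquad Q_2=\lambda^{1+\beta_1'}e^{-2\pi i(t-\theta_2)} .$$
As functions of $p$, they satisfy
\begin{equation}\label{dQ}
dQ_1=2\pi iQ_1(\ell_1+o(1)),\qquad dQ_2=-2\pi iQ_2(\ell_2+o(1)).
\end{equation}

\begin{definition}[Approximable modes]
A \emph{mode of order} $m\ge1$ is a vector field $V=\mathsf E(\lambda,\xi)Q_1^m$, read in one of the charts $\Psi^\pm\psi_\lambda^{-1}$, with $\mathsf E=O(e^{o(\lambda)})$ holomorphic in $\xi$. It is \emph{approximable} if there are a ball $\B$ about $iv_1$ and uniformly bounded holomorphic vector fields $V_T$ on $T^{-1}\B$ such that, for small $\delta,\rho_0$,
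$$V-V_T=O(e^{-(2\pi m+2)T})\quad\text{at near points of scale }T .$$
\end{definition}

\begin{proposition}[Dichotomy for modes]\label{dich}
Let $V=\mathsf EQ_1^m$ be approximable. Either $\mathsf E$ is exponentially small in $\lambda$, or there is $\alpha\le0$ with
\begin{equation}\label{lead}
\mathsf E=\sum_{\nu\in\mathcal N_m,\ \Re\nu=\alpha}\lambda^\nu C_\nu(\xi)+o(\lambda^\alpha),
\end{equation}
where the finitely many $C_\nu$ are not all identically zero. If $m\ge2$, then $\mathsf E\to0$. If $m=1$, then $\mathsf E\to cU$ for a constant $c$. When the limit is zero, $\alpha<0$ in \eqref{lead}.
\end{proposition}

\begin{proof}
Let $W$ and $W_T$ be the components of $e^{-2\pi ims}V$ and $e^{-2\pi ims}V_T$ in the frame $\partial_s,\partial_y$. At near points $s=t-\lambda\zeta_1+o(T)$. So for small $\delta$ we have $W=O(e^{o(T)})$ and $W-W_T=O(e^{-T/2})$ there.

For the appropriate sign, $[X^\pm,V]=2\pi imV$. Hence $\partial_sW$ consists of the components of $e^{-2\pi ims}[Y-X^\pm,V]$. By \eqref{XY} it is $O(e^{-\kappa T/2})$, where $\kappa$ does not depend on the compact range of $\rho$. Thus $\partial_sW_T$ and $W_{T+1}-W_T$ are exponentially small at near points, at a rate independent of that range. They are $O(e^{CT})$ on a ball. By Lemma~\ref{small}, both are $O(e^{-c'T})$ on $T^{-1}\B'$, for some $c'>0$.

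Let $T$ be an integer and $g_T(y)=W_T(iT,y)$. Put $[l]=\Re\langle l,\beta\rangle$. For some $\delta'>0$, the coefficient of $y^l$ in $g_{T+1}-g_T$ is $O(e^{-c'T}\delta'^{-|l|}T^{[l]})$. So the Taylor coefficients of $g_T$ converge to those of a formal series $\hat W=\sum\hat W_ly^l$.

Let $|y_j|\le\frac12\delta'T^{-\Re\beta_j}$ and $k\ge1$. We compare $g_T$ with $\sum_{[l]<k}\hat W_ly^l$. Apart from an initial term, which is $O((C/T)^k)$, the difference consists of monomials of the functions $g_{T'+1}-g_{T'}$. They have $[l]\ge k$ if $T'<T$, and $[l]<k$ if $T'\ge T$. In both cases the monomial is $O(e^{-c'T'}2^{-|l|}(T'/T)^k)$. Summing over $l$ and $T'$, and using the bound on $\partial_sW_T$, we get
\begin{equation}\label{gev}
W_T=\sum_{[l]<k}\hat W_ly^l+O\big((Ck/T)^k+e^{-c'T/2}\big)
\end{equation}
on $T^{-1}\B'$, after shrinking $\B'$. The constants do not depend on $k$.

Now evaluate at near points with a fixed $\rho$, so small that they lie in $T^{-1}\B'$. If $\hat W=0$, choose $k\approx T/(eC)$ in \eqref{gev}. Then $\mathsf E$ is exponentially small. Otherwise we use Lemma~\ref{flowbox} and \eqref{homog}, which give, in the coordinates $p$,
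$$y=\lambda^{-\beta}(\omega(\xi)+o(1)),\qquad\partial_s=\e+o(1),\qquad\partial_{y_j}=\lambda^{1+\beta_j}(U_j+o(1)).$$
Also $t-s=\theta_1+o(1)$. So the terms $y^l\partial_s$ and $y^l\partial_{y_j}$ of $\hat W$ contribute to $\mathsf E$ multiples of $\lambda^\nu(\omega^l\e+o(1))$ and $\lambda^\nu(\omega^lU_j+o(1))$, with $\nu\in\mathcal N_m$. The vector fields $\omega^l\e$ and $\omega^lU_j$ are linearly independent. Keeping the nonzero terms with the largest $\Re\nu$ gives \eqref{lead}. Only the term $\partial_{y_1}$, for $m=1$, has $\Re\nu=0$. So $c$ is the $\partial_{y_1}$-component of $\hat W_0$.
\end{proof}

\subsection{The modes of $F$ and the splitting vectors}

\begin{proposition}\label{split}
The splitting vectors exist. Write
$$B_+=\id+\sum_{m\ge1}\mathsf b_mQ_1^m,\qquad B_-^{-1}=\id-\sum_{m\ge1}\mathsf b'_mQ_2^m .$$
As $\lambda\to\infty$,
$$\mathsf b_1\to c_1U,\qquad\mathsf b'_1\to c_2U',\qquad\mathsf b_m\to0,\quad\mathsf b_m'\to0\quad(m\ge2),$$
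where $c_j$ is a constant that vanishes if and only if $\sigma_j(F)=0$.
\end{proposition}

\begin{proof}
In the chart given by $\Psi^-$ we have $X^-=\e$ and $X^+=h^*\e$. The map $B_0$ preserves $\e$. So at near points
$$X^+=B_+^*\e+O(e^{-\pi\lambda}),\qquad B_+^*\e=\e+\sum_{m\ge1}\mathsf x_mQ_1^m .$$
By Proposition~\ref{approx}(3), with $L$ large, the mode $\mathsf x_mQ_1^m$ is approximable by
$$V_T=\int_0^1e^{-2\pi im\varsigma}\,(\exp\varsigma X_T^-)^*X_T^+\,d\varsigma .$$
Hence $\mathsf x_m\to0$ for $m\ge2$, and $\mathsf x_1\to-2\pi ic_1U$ for a constant $c_1$. By \eqref{dQ} and induction on $m$, the identity $DB_+\cdot B_+^*\e=\e$ gives
$$2\pi im\,\mathsf b_m+\mathsf x_m+\sum_{0<j<m}2\pi ij\,\ell_1(\mathsf x_{m-j})\,\mathsf b_j=o(1).$$
Since $\ell_1(U)=0$, the sum tends to zero. This proves the claims on $\mathsf b_m$.

The mode of order one is also approximable by $X_T^+-X_T^-$. By \eqref{gev},
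$$X_T^+-X_T^-=e^{2\pi is}(\hat W_0+o(1))\quad\text{on }T^{-1}\B'$$
in the frame $\partial_s,\partial_y$. The $\partial_{y_1}$-component of $\hat W_0$ is $-2\pi ic_1$. By \eqref{XY} and Lemma~\ref{small}, $X_T^--\partial_s=O(e^{-c'T})$ on $T^{-1}\B'$, after shrinking $\B'$.

Write $\gamma^\pm=\gamma_1^\pm$. The velocity $\dot\gamma^\pm$ is invariant under $F$ and asymptotic to $\hat X(\gamma^\pm)$. So $\dot\gamma^\pm=X^\pm(\gamma^\pm)$. Let $t=iT$. By \eqref{XY}, $s(\gamma^+(t))-t$ has a finite limit $t_0$. The difference $d(t)=(s,y)(\gamma^+(t))-(s,y)(\gamma^-(t))$ tends to zero, since the curves have the same expansion. It satisfies
$$\dot d=e^{2\pi i(t+t_0)}(\hat W_0+o(1))+O(e^{-c'T/2}|d|).$$
Integrating from infinity gives first $d=O(e^{-2\pi T})$, and then
$$2\pi i\,d=e^{2\pi i(t+t_0)}(\hat W_0+o(1)).$$
By Lemma~\ref{flowbox}, near the curves $\partial_s=O(T^{-2})$ and $\partial_{y_j}=T^{\beta_j-1}(\mathbf f_j+o(1))$, with constant vectors $\mathbf f_j\ne0$. By \eqref{bunch}, $\sigma_1(F)$ exists and equals $-c_1e^{2\pi it_0}\mathbf f_1$. The statements on $B_-^{-1}$ and $\sigma_2$ follow by reversing time.
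\end{proof}

\section{Rigidity. Proofs of Theorems~\ref{rig} and~\ref{coh}}\label{proofs}

Assume now that $c_1c_2\ne0$. Let $\langle\cdot\rangle$ denote the mean over a horizontal unit segment in $t$.

\begin{lemma}[The pairing]\label{pair}
Let $m\ge1$, and let $\mathsf E(\lambda,\xi)=O(\lambda^\alpha)$ be holomorphic in $\xi$. There are invertible linear maps $\mathcal L_1(\xi)$ and $\mathcal L_2(\xi)$, independent of $\mathsf E$, such that
\begin{align*}
\langle(B_+)_*(\mathsf EQ_2^m)\rangle&=(Q_1Q_2)^m(\mathcal L_1\mathsf E+o(\lambda^\alpha)),\\
\langle B_-^*(\mathsf EQ_1^m)\rangle&=(Q_1Q_2)^m(\mathcal L_2\mathsf E+o(\lambda^\alpha)).
\end{align*}
\end{lemma}

\begin{proof}
The first mean is the constant term of a Laurent series in $e^{2\pi it}$ with a pole of order $m$. So it does not change if we truncate $B_+$ after $\mathsf b_mQ_1^m$. After truncation we may compute it near a point $p_\lambda$ at which $Q_1$ equals a small constant $\delta$. Take $p_\lambda$ as the origin. By Proposition~\ref{split} and \eqref{dQ}, the truncated map converges on bounded sets to the shear
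$$p\mapsto p+c_1QU,\qquad Q=\delta e^{2\pi i\ell_1(p)} .$$
Since $\ell_1(U)=0$, its inverse is $p\mapsto p-c_1QU$. It sends the vector field $e^{-2\pi im\ell_2(p)}\mathsf E$ to
$$e^{-2\pi im\ell_2(p)}\exp\big(2\pi imc_1\ell_2(U)Q\big)\,\big(\mathsf E+2\pi ic_1Q\,\ell_1(\mathsf E)U\big).$$
The mean is the term in $Q^m$. Therefore
$$\mathcal L_1\mathsf E=\frac{(2\pi imc_1)^m}{m!}\,\ell_2(U)^{m-1}\big(\ell_2(U)\mathsf E+\ell_1(\mathsf E)U\big).$$
This map is invertible, because $c_1\ne0$, $\ell_2(U)\ne0$ and $\ell_1(U)=0$. The second formula is proved in the same way, since $B_-^*=(B_-^{-1})_*$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{rig}.}
The \emph{center} of the middle strip consists of the points at bounded distance from $\{|Q_1|=|Q_2|\}$. There $|Q_1|\asymp|Q_2|\asymp\q$, where $\q=|Q_1Q_2|^{1/2}$ is exponentially small in $\lambda$. The terms of order at least $j$ of a positive or negative map add up to $O(\q^je^{o(\lambda)})$ at the center.

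\smallskip
\emph{Step 1: the first difference.} Put
$$\Theta_+=\tilde A_+A_+^{-1},\qquad\Theta_-=A_-^{-1}\tilde A_- .$$
By Proposition~\ref{neutral}, $\tilde h=\Theta_+h\Theta_-$. Suppose that $\Theta_\pm-\id$ have no terms of order less than $m$; this is vacuous for $m=1$. Write
$$\Theta_+=\id+\mathsf EQ_1^m+\cdots,\qquad\Theta_-=\id+\mathsf E'Q_2^m+\cdots .$$
The map $(\Phi^+)^{-1}\Phi^-$ reads as $\tilde hh^{-1}$ in the chart given by $\Psi^+$, and as $h^{-1}\tilde h$ in the chart given by $\Psi^-$. At near points, $\tilde hh^{-1}=\Theta_++O(e^{-\pi\lambda})$. For small $\delta$, the terms of order greater than $m$, and the terms quadratic in $\Theta_+-\id$, are $O(e^{-(2\pi m+2)T})$. Hence $\mathsf EQ_1^m$ is approximable, by $V_T=(\Phi_T^+)^{-1}\Phi_T^--\id$. Likewise $\mathsf E'Q_2^m$ is approximable at $v_2$.

If $\mathsf E$ is exponentially small, then it is zero. This follows from Lemma~\ref{watson}, applied to the coefficient of $e^{2\pi im(t-\lambda\zeta_1)}$ in $\tilde A_+-A_+$. So $\mathsf E$ either vanishes or has the form \eqref{lead}. The same holds for $\mathsf E'$, with $\mathcal N'_m$.

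\smallskip
\emph{Step 2: the choice of $\tau$.} Compare the coefficients of $e^{\pm2\pi it}$ in $A_+A_0A_-=B_-B_0B_+$ at the center. The first coefficients of $A_\pm$ and $B_\pm$, in terms of $Q_1$ and $Q_2$, have the same limits $c_1U$ and $c_2U'$. By Step 1 with $m=1$, those of $\tilde A_\pm$ have limits $\tilde c_1U$ and $\tilde c_2U'$, for some constants $\tilde c_j$. The same comparison for $G$ shows that those of $\tilde B_\pm$ have these limits too.

Now take means at the center. Up to $O(\q^3e^{o(\lambda)})$, the only contributions come from the neutral factor and from the derivative of one first term applied to the other. By \eqref{dQ},
\begin{align*}
\langle A_+A_0A_--A_0\rangle&=2\pi iQ_1Q_2\big(c_1c_2\ell_1(U')U+o(1)\big),\\
\langle B_-B_0B_+-B_0\rangle&=-2\pi iQ_1Q_2\big(c_1c_2\ell_2(U)U'+o(1)\big).
\end{align*}
Hence
$$B_0-A_0=2\pi iQ_1Q_2\Big(c_1c_2\big(\ell_1(U')U+\ell_2(U)U'\big)+o(1)\Big).$$
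The vector in the inner parentheses is nonzero, since $\ell_1$ takes the value $\ell_1(U')\ell_2(U)$ on it. The same formula holds for $G$. By Proposition~\ref{neutral}, $\tilde c_1\tilde c_2=c_1c_2$.

Replace $G$ and $\hat\Phi$ by
$$\exp(-\tau X_N)\,G\,\exp(\tau X_N),\qquad\exp(-\tau X_N)\,\hat\Phi\,\exp(\tau\hat X).$$
This preserves \eqref{norm}, and it conjugates $\tilde h$ by the translation by $\tau\e$. So it multiplies $\tilde c_1$ by $e^{2\pi i\tau}$ and $\tilde c_2$ by $e^{-2\pi i\tau}$. We choose $\tau$ so that $\tilde c_1=c_1$. Then also $\tilde c_2=c_2$. It remains to prove that the new $\hat\Phi$ converges.

\smallskip
\emph{Step 3: the transition maps coincide.} Suppose that $\Theta_+\ne\id$ or $\Theta_-\ne\id$. Let $m$ be the first order at which $(\mathsf E,\mathsf E')\ne(0,0)$. Both coefficients tend to zero, by Proposition~\ref{dich} if $m\ge2$ and by Step 2 if $m=1$. Let $\alpha<0$ be the larger of their exponents in \eqref{lead}, ignoring a coefficient that vanishes. At the center, $\Theta_\pm-\id=O(\lambda^\alpha\q^m)$.

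Put $\Upsilon_-=B_-^{-1}\tilde B_-$ and $\Upsilon_+=\tilde B_+B_+^{-1}$. Since $\tilde B_0=B_0$, the identity $\tilde h=\Theta_+h\Theta_-$ becomes
\begin{equation}\label{key}
(B_-^{-1}\Theta_+B_-)\,B_0\,(B_+\Theta_-B_+^{-1})=\Upsilon_-B_0\Upsilon_+ .
\end{equation}
At the center, the left side is $B_0+O(\lambda^\alpha\q^m)$. The right side is
$$B_0+(\Upsilon_--\id)\circ B_0+DB_0\cdot(\Upsilon_+-\id)+o(|\Upsilon_+-\id|).$$
The second term has only negative modes, and the third only positive ones. By Parseval's identity on horizontal unit segments, $\Upsilon_\pm-\id=O(\lambda^\alpha\q^m)$. Hence the right side of \eqref{key} has mean $\langle B_0\rangle+O(\lambda^{2\alpha}\q^{2m})$. Linearizing the left side, we get
\begin{equation}\label{mean}
\langle B_-^*(\Theta_+-\id)\rangle\circ B_0+DB_0\cdot\langle(B_+)_*(\Theta_--\id)\rangle=O(\lambda^{2\alpha}\q^{2m}).
\end{equation}

The terms of $\Theta_-$ of order greater than $m$ contribute $O(\q^{2m+2}e^{o(\lambda)})$ to the second mean. To see this, compute that mean on $\Im(t-\lambda\zeta_1)=\epsilon\lambda$, with $\epsilon$ arbitrarily small. The same holds for $\Theta_+$ and the first mean. Since $B_0=\id+O(\lambda^{-4})$ and $\alpha<0$, Lemma~\ref{pair} turns \eqref{mean} into
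$$\mathcal L_2\mathsf E+\mathcal L_1\mathsf E'=o(\lambda^\alpha).$$

Insert \eqref{lead}. For each $\xi$ we obtain a finite sum of terms $\lambda^\nu$ with constant coefficients and $\Re\nu=\alpha$, and this sum is $o(\lambda^\alpha)$. By (B), the exponents coming from $\mathsf E$ differ from those coming from $\mathsf E'$. Distinct characters $\lambda^{i\Im\nu}$ are orthogonal in the mean with respect to $\log\lambda$. So all coefficients vanish. Since $\mathcal L_1$ and $\mathcal L_2$ are invertible, this contradicts the definition of $\alpha$. Hence $\tilde h=h$, that is, $\Phi^+=\Phi^-$ on the middle strip.

\smallskip
\emph{Step 4: convergence.} Fix $L$. By Step 3, $\Phi_T^+-\Phi_T^-=O(e^{-LT})$ at near points. By Lemma~\ref{small}, it is $O(e^{-LT/3})$ on $T^{-1}\B'$, for a ball $\B'$ about $iv_1$.

Let now $\arg\lambda$ range over a closed interval, of length greater than $\pi$, inside $(\frac\pi2,\frac{3\pi}2+\eta)$ and with $\pi$ in its interior. For small $\xi$, the half-plane $\Im(t-\lambda\zeta_1)\ge\epsilon|\lambda|$ lies in the part of the chart that comes from $S_1$. On it we have new transition maps $h$ and $\tilde h$, and they are positive. Let $E_m(\lambda,\xi)$ be the coefficient of $e^{2\pi im(t-\lambda\zeta_1)}$ in $\tilde h-h$. It is $O(e^{o(|\lambda|)})$.

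Take $\arg\lambda=\pi$ and $T=\rho|\lambda|$, with $\rho$ small and fixed. The points with $t=\lambda\zeta_1+iT+O(1)$ lie in $T^{-1}\B'$ and have forward and backward scale $T$. So $\Phi^+-\Phi^-$, and hence $\tilde h-h$, is $O(e^{-LT/4})$ there. If $L>8\pi m$, then $E_m$ is exponentially small on this ray. By Lemma~\ref{watson}, $E_m=0$. This holds for all $m$, so $\Phi^+=\Phi^-$ on the image of the half-plane.

For large $\Im t$ this image contains an open subset of the component of $\Pi^+\cap\Pi^-$ with $\Im x>0$. So $\Phi^+=\Phi^-$ on that component. The same argument at $-iv_2$, with the sector $S_2$ and lower half-planes, gives equality on the other component.

Thus $\Phi^\pm(x(v_0+u))$ glue to a bounded holomorphic map on $\{0<|x|<\delta,\ |u|<\delta\}$. It extends to $x=0$, and its Taylor series in $x$ is $\hat\Phi(x(v_0+u))$. So the part of degree $j$ of $\hat\Phi$ is $O(C^j)$ at $v_0+u$, for $|u|<\delta$. As in the proof of Proposition~\ref{approx}(2), it is then $O(C^j|z|^j)$ everywhere, with a larger $C$. Hence $\hat\Phi$ converges.\hfill$\Box$

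\medskip
\noindent\emph{Proof of Theorem~\ref{coh}.}
Subtracting $H_N$, we may assume that $\hat H$ and $g$ are $O(|z|^{N+1})$. Add a variable $w\in\C$. The map $\hat\Phi(z,w)=(z,w+\hat H(z))$ conjugates $F\times\id$ to the skew product
$$G(z,w)=(F(z),w+g(z)).$$
We run the preceding proof for this pair, in the charts $\psi_\lambda\times\id$.

All maps that occur commute with translations in $w$, and their $p$-components are the same for both germs. So the variable $w$ never enters the estimates. On the last component, the operator $\F$ is $f\mapsto f\circ F-g$, and Proposition~\ref{approx} holds for it with the same proof. Propositions~\ref{factor} and~\ref{neutral} are unchanged.

The modes $\mathsf E$ and $\mathsf E'$ of Step 1 are multiples of $\partial_w$. In Proposition~\ref{dich}, the term $y^l\partial_w$ has the same exponent as $y^l\partial_s$. This exponent belongs to $\mathcal N_m$ and has negative real part. So Step 2 is not needed. In Lemma~\ref{pair}, $\ell_1(\partial_w)=\ell_2(\partial_w)=0$, and $\mathcal L_1,\mathcal L_2$ act on $\partial_w$ by nonzero scalars. Steps 3 and 4 now show that $\hat H$ converges.\hfill$\Box$

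\section{Examples and a counterexample. Proof of Theorem~\ref{abund}}\label{ex}

Let $\mu_1,\dots,\mu_n\in\C^*$, and let $w_1,\dots,w_n$ be distinct points. Suppose that $\zeta(w)$ satisfies $\zeta'=C\prod_j(w-w_j)^{\mu_j-1}$. Logarithmic differentiation shows that the functions
\begin{equation}\label{SC}
z_j=-\frac{\mu_j}{(w-w_j)\,\zeta'(w)}\quad\text{solve}\quad\frac{dz_j}{d\zeta}=z_j\Big(z_j+\sum_{k\ne j}(1-\mu_k^{-1})z_k\Big).
\end{equation}
The $k$-th basis vector is characteristic, with all directors equal to $-1/\mu_k$. It corresponds to $w\to w_k$. Put $M=1+\sum(\mu_j-1)$. The vector $v_0=(\mu_1,\dots,\mu_n)/M$ is characteristic, with all directors equal to $1/M$. It corresponds to $w\to\infty$. We take the first two basis vectors as $v_1$ and $v_2$.

For any connection, regard $\zeta_2-\zeta_1$ as a function of $\omega$. The solution $\rho Z(\rho\zeta)$ has vertices $\zeta_j/\rho$ and parameter $\rho^\beta\omega$. Differentiating at $\rho=1$ gives
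\begin{equation}\label{euler}
\sum_j\beta_j\omega_j\,\ell_2(U_j)=\zeta_2-\zeta_1\ne0 .
\end{equation}
A similar identity holds at the second vertex.

\medskip
\noindent\emph{Proof of $(1)$.}
Take all $\mu_j=3$, $C=1$ and real $w_1<\dots<w_n$. Then $\zeta$ is a real polynomial with only real critical points, and it has local degree three at $w_1$ and $w_2$.

Consider a ray from $\zeta(w_1)$ or $\zeta(w_2)$ that makes an angle in $(0,3\pi)$ with the segment joining them. Lift it into one of the half-planes $\pm\Im w>0$. The lift cannot return to the real axis. For a nonreal ray this is clear. For a real ray, $\Im\zeta$ would otherwise vanish on the boundary of a bounded domain. So the lift meets no critical point and goes to infinity. After a similarity in $\zeta$, \eqref{SC} therefore gives a solution on $\D$ with the limits required of a connection.

Here all $\beta_j$ and $\beta_j'$ equal $1/3$. The constructions of Section~\ref{geom} still apply, and they depend continuously on $P$, since there are no resonances of order at least two. By \eqref{euler}, $\ell_2(U_{j_1})\ne0$ for some index $j_1$. There is likewise an index $j_2$ at the second vertex.

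Perturb the system to $z_j'=z_j(z_j+\sum_{k\ne j}a_{jk}z_k)$, with $a_{jk}$ near $2/3$. The coordinate axes are eigendirections at $v_1$ and $v_2$. The numbers $\beta_j$ are the $1-a_{k1}$, the numbers $\beta_j'$ are the $1-a_{k2}$, and they can be chosen independently. Choose them distinct and satisfying \eqref{bunch}, with $j_1$ and $j_2$ as the dominant indices, which we relabel as $1$. Require also that
$$\Im\beta_1>\Im\beta_j>0>\Im\beta'_j>\Im\beta'_1\quad(j\ge2),\qquad\Im\beta_1>0>\Im\beta_1' .$$
Then (A) holds. The nonzero elements of $\mathcal N_m$ have negative imaginary part, and those of $\mathcal N'_m$ have positive imaginary part. So (B) holds. All these conditions are open in the space of quadratic maps.\hfill$\Box$

\medskip
\noindent\emph{Proof of $(2)$.}
Put $\mu_1=1/(1-b)$ and $\mu_2=1/(1-a)$. The hypotheses say that $\Re\mu_j>1$ and $M\notin\Z$.

Take the strip $0\le\Im\zeta\le1$. Attach to its lower side the sector $\pi-2\pi\Re\mu_1\le\arg\zeta\le0$. Glue it by the identity along the positive ray, and by $\zeta\mapsto e^{2\pi i\mu_1}\zeta$ from its other side to the negative ray. Attach a sector of opening $2\pi\Re\mu_2-\pi$ at $i$ to the upper side in the same way.

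The resulting surface is completed by three points. Local coordinates at them are $\zeta^{1/\mu_1}$, $(\zeta-i)^{1/\mu_2}$ and $(\zeta-\zeta_*)^{-1/M}$, where $\zeta_*$ is the fixed point of the monodromy at infinity. We get a sphere. Choose a coordinate $w$ on it that sends the three points to $w_1,w_2,\infty$. Then $\zeta''/\zeta'$ is rational and vanishes at infinity. Its only poles are simple poles at $w_j$, with residues $\mu_j-1$. So $\zeta$ is as in \eqref{SC}.

The total angle at each vertex exceeds $2\pi$. Every ray from a vertex, other than the segment $(0,i)$, goes to infinity. So \eqref{SC} is a connection. Condition (A) follows from \eqref{euler}. Finally,
$$\mathcal N_m=\{-m-k\beta_1:k\ge m\}\cup\{1-m-k\beta_1:k\ge m-1\},$$
with $\beta_1=1-b$, and similarly for $\beta_1'=1-a$. So the last hypothesis implies (B).\hfill$\Box$

\medskip
\noindent\emph{Proof of $(3)$.}
The points $\gamma_j^\pm(t)$ depend holomorphically on $F$. The estimates leading to Proposition~\ref{split} are locally uniform in $F\in\mathcal G$, also when $P$ varies in the open set above. In particular, the compact set of Lemma~\ref{small} stays inside $\Omega$ under small perturbations. So $\sigma_1$ and $\sigma_2$ are locally uniform limits of holomorphic maps. It remains to show that, for fixed $P$, neither vanishes identically.

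Let $\mathbf f$ be an eigenvector of $DP(v_1)$ for the eigenvalue $1-\beta_1$, and let $x$ be a linear form with $x(v_1)=1$. Consider
$$F_\epsilon=\exp(P)\circ(\id+\epsilon x^3\mathbf f).$$
For $\epsilon=0$ we have $\gamma^\pm_1=-v_1/t$. Up to a common multiple of $v_1/t^2$, their derivatives in $\epsilon$ at $0$ are $t^{\beta_1-1}k^\pm(t)\mathbf f$. Here $k^\pm$ are the decaying sectorial solutions of the cohomological equation $k(t+1)-k(t)=-t^{-2-\beta_1}$. By the Lipschitz summation formula,
$$k^+(t)-k^-(t)=\sum_{j\in\Z}(t+j)^{-2-\beta_1}=\frac{(-2\pi i)^{2+\beta_1}}{\Gamma(2+\beta_1)}\sum_{m\ge1}m^{1+\beta_1}e^{2\pi imt}.$$
So the derivative of $\sigma_1(F_\epsilon)$ at $0$ is nonzero, and $\sigma_1(F_\epsilon)\ne0$ for small $\epsilon\ne0$. By continuity, the same holds for a long Taylor polynomial of $F_\epsilon$, which belongs to $\mathcal G$. The argument for $\sigma_2$ is the same.\hfill$\Box$

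\medskip
\noindent\emph{Proof of Corollary~\ref{cor}.}
The first claim follows from Theorems~\ref{rig} and~\ref{abund}. If some germ in the formal class of $F$ had a convergent generator, then $\hat X$ would converge, by rigidity. Then $X^+=X^-$, so $c_1=0$ in Proposition~\ref{split}. This contradicts $\sigma_1(F)\ne0$.\hfill$\Box$

\begin{example}[A hypothesis beyond the quadratic part is needed]
Let $P$ be admissible and $F=\exp P$, so that $\sigma_1=\sigma_2=0$. Let $x$ be a linear form with $x(v_0)=1$, and regard $P$ as a derivation. With the Bernoulli numbers $b_j$, the series $\hat H=\sum_j b_jP^j(x)/j!$ solves $\hat H\circ F-\hat H=P(x)$. On the line $\C v_0$ it equals $\sum_jb_jx^{j+1}$, which diverges. So the conclusion of Theorem~\ref{coh} fails for $F$.
\end{example}

\section{Prospects}

\subsection{Is a generic germ rigid?}
Our theorems concern an open set of quadratic parts, and we do not claim that this set is dense. The proof uses an attracting direction $v_0$, two directions $v_1,v_2$ joined by a connection, and sectors wide enough for Lemma~\ref{watson}. Quadratic parts without an attracting direction, and germs of higher order, remain open. So does the description of the moduli when a splitting vector vanishes.

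\subsection{Computing the analytic invariants from the formal ones}
By Theorem~\ref{rig}, \'Ecalle's invariants of a rigid germ are functions of its formal class. Lemma~\ref{pair} suggests a recursion that recovers them, mode by mode, from $A_0$ and $B_0$. It would be useful to make this recursion explicit, and to describe which formal classes contain a convergent germ.

\section{Appendix}

\noindent\emph{Proof of Lemma~\ref{flowbox}.}
In the coordinates $(r,u)$ of Subsection~\ref{local}, the trajectories of $Y$ satisfy
$$du/dr=\beta u+O(e^{-r}),\qquad d\zeta/dr=e^r\big(\varpi(u)+O(e^{-r})\big).$$
Here $r$ lies in a half-strip about $\Im r=\pi/2$, and we fix $r_0$ far out on its middle line. Since $\Re\beta_j>0$, integration from $+\infty$ and a contraction give a solution $u_*=O(e^{-r})$. Subtract it. The linear part is now $\beta+g_1(r)$, with $g_1=O(e^{-r})$.

To remove $g_1$ by a substitution $I+S(r)$, we must solve $S'=\beta S-S\beta+g_1(I+S)$. Integrate the entry $(j,k)$ from $+\infty$ if $\Re(\beta_j-\beta_k)\ge0$, and from $r_0$ otherwise. For small $\epsilon>0$ this is a contraction on matrices of size $O(e^{-\epsilon r})$. We obtain a coordinate $\tilde u=u+o(1)$ in which
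$$d\tilde u/dr=\beta\tilde u+O(e^{-r}|\tilde u|^2).$$

Follow the trajectory through $(r,\tilde u)$ back to $r_0$. Put $y=e^{-\beta r_0}\tilde u(r_0)$, and let $s$ be the time elapsed since $r_0$. Then $Y=\partial_s$. Along the way $\tilde u(r')=O(e^{-b\Re(r-r')})$, where $b=\min_j\Re\beta_j$. By variation of constants and \eqref{bunch},
$$e^{\beta r}y-\tilde u=O\Big(\int_{r_0}^re^{(\Re\beta_1-2b)\Re(r-r')}e^{-\Re r'}|dr'|\Big)\longrightarrow0$$
as $\Re r\to\infty$. By dominated convergence, $e^{-r}(s-s_0)\to0$. The map $z\mapsto z/T$ adds $\log T$ to $r$ and fixes $u$, so the lemma follows.\hfill$\Box$

\medskip
\noindent\emph{Proof of Lemma~\ref{small}.}
Suppose that the lemma fails. Then there are plurisubharmonic functions $\varphi_k\le C$ on $\B$, with $\varphi_k\le-c$ on compact sets exhausting $\Omega$, and points $z_k\to iv_1$ with $\varphi_k(z_k)>-c/2$. Let $\varphi$ be the upper semicontinuous regularization of $\limsup_k\varphi_k$. It is plurisubharmonic, and $\varphi\le-c$ on the open set $\Omega$. Hartogs' lemma \cite{Ho} states that $\limsup_k\sup_{\mathcal K}\varphi_k\le\sup_{\mathcal K}\varphi$ for compact $\mathcal K$. It gives $\varphi(iv_1)\ge-c/2$.

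Use the coordinates $(s_0-i,y_0)$, centered at $iv_1$. For $0<\rho<1$, the linear map $(s_0-i,y_0)\mapsto(\rho(s_0-i),\rho^\beta y_0)$ sends $\Omega$ into itself. Let $\varphi_\rho$ be the composition of $\varphi$ with this map. Fix a small ball about the origin, and let $\theta>0$ be the proportion of its volume occupied by $\Omega$. By upper semicontinuity, $\varphi_\rho\le\varphi(iv_1)+o(1)$ on this ball as $\rho\to0$. The sub-mean inequality gives
$$\varphi(iv_1)\le-\theta c+(1-\theta)\varphi(iv_1)+o(1).$$
So $\varphi(iv_1)\le-c$, a contradiction.\hfill$\Box$

\end{document}
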